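\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\title{Tagged Particle in the Zero-Range Process out of Equilibrium in Dimension Two and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a prescribed tagged particle in a finite-range, mean-zero zero-range process on the discrete torus of dimension $d\ge2$, started out of equilibrium. The jump rate is Lipschitz and grows linearly, and it need not be monotone. We prove that, in the diffusive scaling, the particle converges to a diffusion whose covariance is determined by the solution of the hydrodynamic equation. Such a result was known in dimension one. The initial configuration may be deterministic, and any of its particles may be tagged. The main step shows that, after any positive macroscopic time, the tagged particle is asymptotically absolutely continuous with respect to a particle chosen at random. For this we write a second moment as the time that a pair of random walks spends on the diagonal.
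\end{abstract}

\maketitle

\section{Introduction}

This paper is about the motion of one given particle in a system of interacting particles away from equilibrium. The system is the zero-range process on the torus $(\ZZ/N\ZZ)^d$. A site holding $k$ particles releases one of them, chosen uniformly, at rate $g(k)$. The released particle makes a jump of law $p$, with mean zero and covariance matrix $\Gamma$. A tagged particle is thus a martingale, but its jump rate depends on the number of particles that share its site. To find its scaling limit, one has to prove local equilibrium along its own trajectory.

In equilibrium the problem is solved by ergodic theory, see \cite{kv} for the exclusion process and \cite{saada} for the zero-range process. Out of equilibrium, a particle \emph{chosen at random} can be studied through the hydrodynamics of coloured particles, see \cite{quastel,rez} and, for the zero-range process, \cite{jank}. These averaged results give no information on a prescribed particle. The closest earlier work is that of Jara, Landim and Sethuraman \cite{jls}, who proved the invariance principle for a prescribed particle in mean-zero zero-range processes with linearly growing rates, in dimension one. Sublinear rates are treated in \cite{jls2} and a random environment in \cite{hls}, again in dimension one. The reason for this restriction is that the entropy method bounds the time-averaged Dirichlet form of the whole system by $N^{d-2}$. This controls the neighbourhood of a single particle only when $d=1$. To our knowledge, the problem has remained open for every $d\ge2$.

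Our goal is to solve it for a class of rates that contains the one of \cite{jls}. The starting point is an idea of Baldasso, Menezes, Neumann and Souza \cite{bmns}, who studied the exclusion process with slow boundary. Having no use for an explicit form of the stationary measure, they express its two point function as the time that an auxiliary walk of two particles spends on the diagonal. Some transitions of that walk are slow. They handle these by cutting the path into pieces of an ordinary walk, separated by independent trials, so that the slow part costs a geometric number of attempts.

We apply this scheme to a different two point function. Suppose that the occupation variables are observed at all times, but the labels are not. The tag then has a conditional law $\pi_t$. The mean of $\sum_x\pi_t(x)^2$ is the probability that two conditionally independent copies of the tag are at the same site. Although the process has no duality, the steps of the difference of the two copies have mean zero and covariance $\Gamma$, whatever the other particles do. The slow part now lies on the diagonal itself: two copies carried by a particle that is alone at its site cannot separate. They must wait for another particle, and each meeting gives them one trial.

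Let us describe the results. The density of particles follows the hydrodynamic equation
\begin{equation}\label{pde}
\partial_s\rho=\frac12\sum_{a,b=1}^d\Gamma_{ab}\,\partial_a\partial_b\,\Phi(\rho),\qquad \rho(0,\cdot)=\gamma,
\end{equation}
where $\Phi(\rho)$ is the mean of $g$ in equilibrium at density $\rho$. We first show that, after any positive macroscopic time, the law of the tagged system is dominated by a constant times the law of the system with a random tag, up to a small error. We deduce that the rescaled trajectory converges to the solution of
\begin{equation}\label{sde}
dx_s=\Big(\frac{\Phi(\rho(s,x_s))}{\rho(s,x_s)}\Big)^{1/2}\,\Gamma^{1/2}\,dB_s ,
\end{equation}
where $B$ is a standard Brownian motion in $\RR^d$, and that distinct particles become independent. We assume that $\gamma$ is smooth and positive. Sublinear rates are not covered.

The main difficulty is to bound the time during which the tag stays alone. Since $g$ is not monotone, there is no comparison with equilibrium that would exclude empty regions. We use instead that a particle which is alone moves independently of all the others. We combine this with a polynomial bound on the proportion of nearly empty boxes.

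Several tools come from elsewhere. Two walks in a common environment are a classical device for second moments, see \cite{bs,rs}. The bound on empty boxes uses the entropy production inequality of \cite{gpv}, Stein's equation for birth and death chains \cite{bx}, and an $H^{-1}$ estimate in the spirit of \cite{cy,govw}. For monotone rates in dimensions one and two, quantitative hydrodynamic estimates are proved by other means in \cite{mmm}.

Section \ref{s2} contains the definitions and the two theorems. Theorem \ref{t1} is proved in Section \ref{s3}, assuming one estimate that does not involve the tag. Tightness is checked in Section \ref{s4}. Section \ref{s5} proves that estimate and the Replacement Lemmas. Sections \ref{s6} and \ref{s7} identify the limit points and finish the proof of Theorem \ref{t2}. Two auxiliary lemmas are left to the appendices.

\section{Notation and main results}\label{s2}

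\subsection{The Model}
Fix $d\ge2$. Let $\TT_N=(\ZZ/N\ZZ)^d$, and let $|z|$ be the nearest-neighbour graph distance from $z$ to the origin. A configuration is an element $\eta$ of $\{0,1,2,\dots\}^{\TT_N}$. We write $|\eta|$ for its number of particles and $\delta_x$ for the configuration with a single particle at $x$.

Let $p$ be a probability on $\ZZ^d\setminus\{0\}$ with finite support, mean zero and covariance matrix $\Gamma$. We assume that every point of $\ZZ^d$ is a sum of elements of the support. Then $z$ is a sum of at most $C|z|$ of them. The rate $g$ satisfies, for some $a_0,a_1>0$ and all $k\ge0$,
\begin{equation}\label{g}
g(0)=0,\qquad g(k)\ge a_0k,\qquad |g(k+1)-g(k)|\le a_1 .
\end{equation}
In particular $\sigma(k):=g(k)/k\in[a_0,a_1]$ for $k\ge1$. A non-monotone example is $g(k)=k+2\cdot\Ind{k\text{ odd}}$.

The particles are labelled. Each particle at $x$ jumps to $x+z$ at rate $p(z)\sigma(\eta(x))$. Let $(\mathcal F_t)$ be the filtration of the labelled system. The configuration $\eta_t$ is a Markov process with generator
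\[
Lf(\eta)=\sum_{x,z}p(z)\,g(\eta(x))\big[f(\eta-\delta_x+\delta_{x+z})-f(\eta)\big],
\]
and we denote its law by $\mu_t$. If $X_t$ is the position of one tagged particle, then $(\eta_t,X_t)$ is also Markov with respect to $(\mathcal F_t)$. Time is not accelerated, so the macroscopic time $s$ corresponds to $t=sN^2$. As $|\eta|$ is conserved, all computations with generators can be made on finite sets and then summed over $|\eta|$.

For $\varphi\ge0$, consider the probability on $\{0,1,\dots\}$ that gives $k$ a weight proportional to $\varphi^k/(g(1)\cdots g(k))$. Write $\tilde u(\varphi)$ for the mean of a function $u$ under this law, and $R(\varphi)$ for the mean of $k$. Then $\tilde g(\varphi)=\varphi$. The function $R$ is a smooth bijection of $[0,\infty)$ with $R'>0$, and $\Phi$ is its inverse. The product measure $\nu$ whose marginals have parameter $\varphi=1$ is invariant \cite[Chapter 2]{kl}.

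\subsection{Initial conditions}
Let $\gamma:\RR^d\to(0,\infty)$ be smooth and $\ZZ^d$-periodic. Equation \eqref{pde} has a unique smooth periodic solution, which takes values in $[\min\gamma,\max\gamma]$, see \cite[Chapter V]{lsu}. Put
\[
\varrho_t(x)=\rho(t/N^2,x/N),\qquad \varphi_t(x)=\Phi(\varrho_t(x)).
\]
Let $r=\lfloor\sqrt N\rfloor$, and let $J$ be the probability on $\TT_N$ proportional to $e^{-|z|/r}$. It satisfies $\max J\le Cr^{-d}$ and $\sum_z|z|J(z)\le Cr$. Define
\[
\bar\eta(x)=\sum_zJ(z)\,\eta(x+z),\qquad \bar g(x)=\sum_zJ(z)\,g(\eta(x+z)).
\]

\begin{defn}
The initial laws $\mu_0=\mu_0^N$ are \emph{well prepared} if there are $C_0>0$ and $\kappa\in(0,1/4]$ such that
\begin{equation}\label{init}
H(\mu_0|\nu)\le C_0N^d,\qquad
\EE\Big[\frac1{N^d}\sum_x\big(\bar\eta_0(x)-\gamma(\tfrac xN)\big)^2\Big]\le C_0N^{-\kappa},
\end{equation}
where $H$ is the relative entropy.
\end{defn}

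Product measures with parameters $\Phi(\gamma(x/N))$ are well prepared. They remain so if the marginal at the origin is size-biased and a particle there is tagged, which is the initial state of \cite{jls}. Uniformly bounded deterministic configurations are well prepared as soon as the second condition holds. \emph{From now on the initial laws are well prepared, and the tagged particles are chosen at time zero in an arbitrary way.}

The letters $c$ and $C$ denote positive constants that may depend on $d,p,g,\gamma,C_0,\kappa$, on the time horizon $T$ and on fixed test functions. The parameter $N$ is always taken large. Notice that \eqref{init} gives $\EE|\eta_t|^2\le CN^{2d}$.

\subsection{Loss of memory}
Define
\[
m_t(\eta,x)=\PP(\eta_t=\eta,\,X_t=x),\qquad \mu^*_t(\eta,x)=\mu_t(\eta)\,\eta(x).
\]
The second measure is the sum of the first over all possible tags. Hence $N^{-d}\mu_t^*$ describes, up to normalization, a particle chosen at random. The mass of $m_t$ that is not dominated by $M$ times this measure is
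\[
D_t(M)=\sum_{\eta,x}\big(m_t(\eta,x)-MN^{-d}\mu_t^*(\eta,x)\big)_+ .
\]
Since $m_t$ and $\mu_t^*$ solve the same forward equation, $D_t(M)$ is non-increasing in $t$.

\begin{teo}[Loss of Memory]\label{t1}
For every $T>0$ there is $C>0$ such that, for all $M\ge1$,
\[
\limsup_{N\to\infty}D_{TN^2}(M)\le CM^{-\kappa/20}.
\]
\end{teo}

\subsection{Invariance Principle}
Fix $n_0\ge1$ and tag $n_0$ distinct particles. Lift their trajectories $X^i$ to $\ZZ^d$, and set $x^{N,i}_s=X^i_{sN^2}/N$.

\begin{teo}[Invariance Principle]\label{t2}
Assume that $x_0^{N,i}\to u_i\in\RR^d$ in probability for each $i$. Then, for every $T>0$, the process $(x^{N,1},\dots,x^{N,n_0})$ converges in law in the Skorohod space $D([0,T],(\RR^d)^{n_0})$. The limit consists of independent solutions of \eqref{sde} started from $u_1,\dots,u_{n_0}$.
\end{teo}

\section{Proof of Theorem \ref{t1}}\label{s3}

We state four lemmas, derive the theorem, and then return to the proofs. Fix $T$, put $t_0=TN^2/4$, and write
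\[
\Av F=\frac1{N^{d+2}}\int_0^{TN^2}\sum_{x\in\TT_N}F(t,x)\,dt .
\]
Let $\Lambda_\ell=\{0,\dots,\ell-1\}^d$, and let $o^\ell_t(x)$ be the proportion of sites of $x+\Lambda_\ell$ that are occupied at time $t$. The first lemma says that few boxes are nearly empty. It is proved in Subsection \ref{s53}, independently of the present section.

\begin{lema}\label{sparse}
There is $c_0>0$ such that $\Av\PP\big(o_t^\ell(x)<c_0\big)\le C\ell^{-\kappa/2}$ for all $1\le\ell\le N$.
\end{lema}

The tag is \emph{alone} at time $t$ if $\eta_t(X_t)=1$. The time for which it has been alone is
\[
A_t=t-\sup\{t'\le t:\eta_{t'}(X_{t'})\ge2\},\qquad\text{with }\sup\emptyset=0.
\]
Set $\varepsilon=\kappa/(2d+6)$, $\ell_*=\lfloor N^{1-\varepsilon}\rfloor$, $n_*=\lceil\log^2N\rceil$ and $L_*=n_*\ell_*^2$. Define
\[
\GG=\{A_t<2L_*\text{ for all }t\le TN^2\}.
\]

\begin{lema}\label{good}
$\PP(\GG)\to1$ as $N\to\infty$.
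\end{lema}

Let $\HH$ be the $\sigma$-algebra generated by $X_0$ and the whole trajectory $(\eta_t)_{t\ge0}$. For $L\ge1$, let
\[
\pi^L_t(x)=\PP\big(X_t=x,\ A_t\le L,\ \GG\,\big|\,\HH\big).
\]
The central estimate concerns the two point function of $\pi_t^L$.

\begin{lema}\label{twopoint}
For all $z\in\TT_N$ and $1\le L\le t_0$,
\[
\int_{2t_0}^{TN^2}\EE\Big[\sum_x\pi^L_t(x)\,\pi^L_t(x+z)\Big]dt\le C\big(1+L\,\Ind{z=0}\big)N^{2-d}.
\]
\end{lema}

The last lemma allows us to keep $L$ bounded.

\begin{lema}\label{age}
For all $L\ge1$, we have $\displaystyle\int_{3t_0}^{TN^2}\PP(\GG,\ A_t>L)\,dt\le CL^{-\kappa/10}N^2$.
\end{lema}

\begin{proof}[Proof of Theorem \ref{t1}]
The restriction of $m_t$ to the event $\GG\cap\{A_t\le L\}$ is $\mu_t(\eta)\,\EE[\pi_t^L(x)\,|\,\eta_t=\eta]$. It is carried by the pairs with $\eta(x)\ge1$. The inequality $(a-b)_+\le a^2/b$ and Jensen's inequality give
\[
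D_t(M)\le\PP(\GG^c)+\PP(\GG,\ A_t>L)+\frac{N^d}M\,\EE\Big[\sum_x\pi_t^L(x)^2\Big].
\]
Average over $t\in[3t_0,TN^2]$, and recall that $D_t(M)$ is non-increasing. By Lemmas \ref{good}, \ref{twopoint} and \ref{age},
\[
\limsup_{N\to\infty}D_{TN^2}(M)\le C\big(L^{-\kappa/10}+L/M\big).
\]
Choose $L=\sqrt M$.
\end{proof}

Lemmas \ref{good} and \ref{age} rely on the following estimate. Call a site $x$ \emph{$\ell$-sparse at time $t$} if $o_t^\ell(y)<c_0$ for each of the $\ell^d$ boxes $y+\Lambda_\ell$ that contain $x$. This event belongs to $\HH$.

\begin{lema}\label{meet}
There is $\ell_0$ such that, for $\ell_0\le\ell\le N$, $n\ge1$ and $t\ge n\ell^2$,
\[
\PP\Big(A_t\ge n\ell^2,\ \text{and for all }1\le j\le n,\ X_{t-j\ell^2}\text{ is not $\ell$-sparse at time }t-(j-1)\ell^2\Big)\le e^{-cn}.
\]
\end{lema}

\begin{proof}
Condition on the past at time $t-n\ell^2$. We may assume that the tag is alone at that time. From then on, run a zero-range process $\zeta$ started from $\eta-\delta_X$, and an independent walk $Y$ started from $X$, with jump rates $g(1)p(\cdot)$. Until $Y$ first meets a particle of $\zeta$, the pair $(\zeta+\delta_Y,Y)$ evolves as $(\eta,X)$.

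On the event in the statement, the following holds for each of the $n$ times $t'=t-j\ell^2$. The configuration $\zeta_{t'+\ell^2}$ has at least $c_0\ell^d-1$ occupied sites within sup-distance $\ell$ of $Y_{t'}$, and $Y_{t'+\ell^2}$ is none of them. By the local limit theorem \cite[Chapter 2]{ll}, the walk moves in time $\ell^2$ to any given site within that distance with probability at least $c\ell^{-d}$. Condition on the whole trajectory of $\zeta$ and apply the Markov property of $Y$. If $\ell_0$ is large, each of the $n$ steps contributes a factor at most $1-c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{good}]
If some site is $\ell_*$-sparse, then at least $\ell_*^d$ sites $y$ satisfy $o^{\ell_*}(y)<c_0$. By Lemma \ref{sparse}, the expected time in $[0,TN^2]$ during which such a site exists is at most $CN^2(N/\ell_*)^d\ell_*^{-\kappa/2}$. On $\GG^c$ we have $A_t\ge L_*$ during a time at least $L_*$. Therefore, by Lemma \ref{meet},
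\[
\PP(\GG^c)\le\frac1{L_*}\int_0^{TN^2}\PP(A_t\ge L_*)\,dt
\le\frac{CN^2}{n_*\ell_*^2}\Big(e^{-cn_*}+n_*\Big(\frac N{\ell_*}\Big)^d\ell_*^{-\kappa/2}\Big).
\]
This tends to zero because $\varepsilon(d+2)<(1-\varepsilon)\kappa/2$.
\end{proof}

We come to the two point function.

\begin{proof}[Proof of Lemma \ref{twopoint}]
Given $\HH$, the tag moves by the following rule. When a particle leaves its site, and that site held $k$ particles, the tag follows with probability $1/k$. Let $X'$ be a second tag, started from $X_0$, that obeys the same rule with independent coins. Then $X$ and $X'$ are independent and identically distributed given $\HH$, and $(\eta,X,X')$ is a Markov process. Put $Z_t=X'_t-X_t$, and let $\GG_0\supset\GG$ be the event that $A_t<2L_*$ for all $t\le t_0$. We have
\begin{equation}\label{replica}
\EE\Big[\sum_x\pi^L_t(x)\,\pi^L_t(x+z)\Big]\le\PP\big(Z_t=z,\ A_t\le L,\ \GG_0\big).
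\end{equation}

\emph{Step 1: the underlying walk.} We distinguish three kinds of states.
\begin{itemize}
\item The tags are \emph{apart} if $Z\ne0$. Then $Z$ jumps by $e$ at rate $\sigma(\eta(X'))p(e)+\sigma(\eta(X))p(-e)$.
\item They are \emph{together} if $Z=0$ and $k=\eta(X)\ge2$. Then $Z$ jumps by $e$ at rate $\sigma(k)(1-1/k)[p(e)+p(-e)]$.
\item They are \emph{stuck} if $Z=0$ and $\eta(X)=1$. Then $Z$ does not move.
\end{itemize}
So the total jump rate $\lambda_t$ of $Z$ lies in $[a_0,2a_1]$ unless the tags are stuck.

Let $\NN_t$ be the number of jumps of $Z$ up to time $t$, and let $S_j$ be its position after $j$ jumps. If $Z$ makes only finitely many jumps, continue $S$ by independent steps of law $p$. Given the past, each step of $S$ has a law that is a mixture of $p(\cdot)$ and $p(-\cdot)$. It therefore has mean zero and covariance $\Gamma$. By Lemma \ref{local}, for every fixed $B$,
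\begin{equation}\label{hk}
\PP(S_j=z)\le C_B\,j^{-d/2},\qquad 1\le j\le BN^2,\quad z\in\TT_N.
\end{equation}
The same bound holds for the continuation of $S$ after any of its steps, conditionally on the past.

\emph{Step 2: the delay on the diagonal.} We claim that, for $c_1=\min\{a_0/4,1/T\}$,
\begin{equation}\label{delay}
\PP\big(\GG_0,\ \NN_{t_0}<c_1t_0\big)\le e^{-c\log^2N}.
\end{equation}
Since $d\ge2$, the bound \eqref{hk} shows that the conditional mean number of future zeros of $(S_j)_{j\le N^2}$ is always at most $C\log N$. Apply Markov's inequality after every $2C\log N$ zeros. It follows that there are at most $\log^3N$ zeros, except with probability $e^{-c\log^2N}$.

A tag that jumps onto the site of the other creates a site with at least two particles. Thus the tags can become stuck only from a state in which they are together. The rate of this transition is at most $g(2)$ if $k=2$, and at most $g(k)/k^2$ if $k>2$. In both cases it is at most $2a_1$, whereas the rate of separation is at least $a_0$. Each period spent together is therefore a trial that ends in separation with conditional probability at least $a_0/(a_0+2a_1)$. Consequently, except with probability $e^{-c\log^2N}$, none of the first $N^2+1$ visits of $Z$ to $0$ contains more than $\log^2N$ stuck periods.

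While the tags are stuck, $X$ is alone. Hence on $\GG_0$ each stuck period has length at most $2L_*$ within $[0,t_0]$. Suppose that $\GG_0$ holds, that $\NN_{t_0}<c_1t_0\le N^2$, and that neither exceptional event occurs. Then the tags are stuck during at most $2L_*\log^5N\le t_0/2$ units of time before $t_0$, so $\int_0^{t_0}\lambda_t\,dt\ge a_0t_0/2$. Now $\NN$ is a Poisson process of rate one run with this clock. It makes fewer than $a_0t_0/4$ jumps by the time the clock reaches $a_0t_0/2$ with probability at most $e^{-ct_0}$. This proves \eqref{delay}.

\emph{Step 3: occupation times.} The event $\GG_0$ is determined at time $t_0$. Hence
\[
\EE\Big[\mathbf 1_{\GG_0}\int_{t_0}^{TN^2}\lambda_t\,\Ind{Z_t=z}\,dt\Big]
=\EE\Big[\mathbf 1_{\GG_0}\,\#\{\NN_{t_0}\le j<\NN_{TN^2}:S_j=z\}\Big].
\]
The variable $\NN_{TN^2}$ is dominated by a Poisson variable of mean $2a_1TN^2$. By \eqref{delay} and the Cauchy--Schwarz inequality, the events $\{\NN_{t_0}<c_1t_0\}$ and $\{\NN_{TN^2}>4a_1TN^2\}$ contribute less than any power of $1/N$. By \eqref{hk}, the rest is at most
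\[
\sum_{c_1t_0\le j\le4a_1TN^2}\PP(S_j=z)\le CN^{2-d}.
\]
For $z\ne0$, this and \eqref{replica} prove the lemma.

For $z=0$ we obtain that the mean time spent together in $[t_0,TN^2]$, on $\GG_0$, is at most $CN^{2-d}$. Since the rate of becoming stuck is bounded, the mean number of stuck periods that begin in this interval, on $\GG_0$, is also at most $CN^{2-d}$. Suppose that the tags are stuck at a time $t\ge2t_0$ with $A_t\le L$. Then the current stuck period began in $[t-L,t]\subset[t_0,TN^2]$. Each period accounts for a set of such times of measure at most $L$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{age}]
On $\GG$ we have $A_t<2L_*$. By a dyadic decomposition, it is enough to prove that
\begin{equation}\label{dyadic}
\int_{3t_0}^{TN^2}\PP(\GG,\ L\le A_t<2L)\,dt\le CL^{-\kappa/10}N^2,\qquad 1\le L\le2L_*.
\end{equation}
We may assume that $L$ exceeds a large constant. Take $n=\lceil\log^2L\rceil$ and $\ell=\lfloor\sqrt{L/n}\rfloor$, so that $\ell_0\le\ell\le N$ and $n\ell^2\le L\le4n\ell^2$.

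Apply Lemma \ref{meet}. Outside an event of probability $e^{-cn}$, the event in \eqref{dyadic} implies that, at one of the $n$ times $t'=t-j\ell^2\ge2t_0$, the site $X_{t'}$ is $\ell$-sparse at time $t'+\ell^2$. At such a time $A_{t'}\le2L$. Put $\hat\pi_t(y)=\ell^{-d}\sum_{x\in y+\Lambda_\ell}\pi^{2L}_t(x)$. By the definition of a sparse site, the left hand side of \eqref{dyadic} is at most
\[
TN^2e^{-cn}+n\int_{2t_0}^{TN^2-\ell^2}\EE\Big[\sum_y\hat\pi_t(y)\,\Ind{o^\ell_{t+\ell^2}(y)<c_0}\Big]dt .
\]
Expanding the square and using Lemma \ref{twopoint} and $d\ge2$, we get
\[
\int_{2t_0}^{TN^2}\EE\Big[\sum_y\hat\pi_t(y)^2\Big]dt\le C(1+L\ell^{-d})N^{2-d}\le CnN^{2-d}.
\]
The Cauchy--Schwarz inequality and Lemma \ref{sparse} now bound the left hand side of \eqref{dyadic} by $CN^2(e^{-cn}+n^{3/2}\ell^{-\kappa/4})$. This is at most $CL^{-\kappa/10}N^2$.
\end{proof}

\section{Tightness}\label{s4}

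\begin{prop}\label{tight}
The laws of $(x^{N,1},\dots,x^{N,n_0})$ are tight, and their limit points are carried by continuous paths. Moreover, $\sup_N\EE[\sup_{s\le T}|x^{N,i}_s-x_0^{N,i}|^4]<\infty$.
\end{prop}

\begin{proof}
Since $p$ has mean zero, $y^{N,i}=x^{N,i}-x^{N,i}_0$ is a martingale. Its jumps have size $O(1/N)$. Distinct particles never jump simultaneously, so the matrix of predictable covariations is
\begin{equation}\label{qv}
\<y^{N,i},y^{N,j}\>_s=\Ind{i=j}\,\Gamma\,\frac1{N^2}\int_0^{sN^2}\sigma(\eta_t(X^i_t))\,dt .
\end{equation}
It is Lipschitz in $s$, uniformly in $N$. Tightness follows from \cite[Theorem VI.4.13]{js}, and continuity of the limit points from the size of the jumps. The moment bound follows from Burkholder's inequality.
\end{proof}

\section{Replacement Lemmas and Energy Estimate}\label{s5}

The first three subsections concern the unlabelled process and lead to Lemma \ref{sparse}. The last one combines them with Theorem \ref{t1}.

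\subsection{Dirichlet form}
For a configuration $\zeta$ and a site $x$, let
\[
\psi_t(\zeta,x)=\mu_t(\zeta+\delta_x)\,g(\zeta(x)+1).
\]
For every bounded function $F$,
\begin{equation}\label{mecke}
\sum_\zeta\psi_t(\zeta,x)F(\zeta)=\EE\big[g(\eta_t(x))\,F(\eta_t-\delta_x)\big].
\end{equation}
In particular, $\Av\sum_\zeta\psi_t(\zeta,x)\le C$.

\begin{lema}\label{db}
For all $z\in\TT_N$, we have $\Av\sum_\zeta|\psi_t(\zeta,x)-\psi_t(\zeta,x+z)|\le C|z|/N$.
\end{lema}

\begin{proof}
If $f_t=d\mu_t/d\nu$, then $\psi_t(\zeta,x)=\nu(\zeta)f_t(\zeta+\delta_x)$. The time integral of the Dirichlet form of $\sqrt{f_t}$ is bounded by the initial entropy \cite[Appendix 1, Theorem 9.2]{kl}. Thus
\[
\sum_ep(e)\,\Av\sum_\zeta\Big(\sqrt{\psi_t(\zeta,x)}-\sqrt{\psi_t(\zeta,x+e)}\Big)^2\le\frac{H(\mu_0|\nu)}{N^{d+2}}\le\frac C{N^2}.
\]
For $z$ in the support of $p$, the claim follows by the Cauchy--Schwarz inequality. A general $z$ is a sum of at most $C|z|$ such steps, and $\Av$ is invariant under translations.
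\end{proof}

\subsection{Replacement Lemma in the bulk}
Let $J'$ be either the uniform probability on $\Lambda_\ell$, with $1\le\ell\le r$, or the probability $J$. In the second case we set $\ell=r$. For a function $u$, write $u^{J'}(x)=\sum_wJ'(w)u(\eta(x+w))$.

\begin{lema}[Replacement Lemma]\label{bulk}
For every Lipschitz function $u$ and every $K>0$,
\[
\Av\EE\Big[\,\big|u^{J'}_t(x)-\tilde u(\bar g_t(x))\big|\,\Ind{\bar g_t(x)\le K}\Big]\le C\Big(\frac rN+\frac1{\ell^d}\Big)^{1/2}.
\]
\end{lema}

\begin{proof}
Fix $x$ and omit it from $\bar g$ and $u^{J'}$. Let $W=u^{J'}-\tilde u(\bar g)$, and let $\theta(W)$ be $W$ truncated to $[-1,1]$. Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $[0,K]$ and to $0$ beyond $K+1$. With $h_\varphi$ given by Lemma \ref{stein}, define
\[
\Theta(\eta,k)=\chi(\bar g)\,\theta(W)\,h_{\bar g}(k).
\]
This function is bounded and Lipschitz in $(u^{J'},\bar g)$, uniformly in $k$. It therefore changes by at most $C\ell^{-d}$ when one particle is removed from $\eta$. By \eqref{poisson},
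\[
\chi(\bar g)\theta(W)W=\sum_{w,z}J'(w)J(z)\Big[g(\eta(x+w))\,\Theta\big(\eta,\eta(x+w)-1\big)-g(\eta(x+z))\,\Theta\big(\eta,\eta(x+w)\big)\Big].
\]
Put $F_w(\zeta)=\Theta(\zeta,\zeta(x+w))$. For $z\ne w$, the bracket equals
\[
g(\eta(x+w))\,F_w(\eta-\delta_{x+w})-g(\eta(x+z))\,F_w(\eta-\delta_{x+z}),
\]
up to an error at most $C\ell^{-d}[g(\eta(x+w))+g(\eta(x+z))]$. The terms with $z=w$ carry a weight $J(w)\le Cr^{-d}$. Hence \eqref{mecke} and Lemma \ref{db} give
\[
\Av\EE\big[\chi(\bar g)\theta(W)W\big]\le C\big(r/N+\ell^{-d}\big).
\]
Since $\theta(W)W=\min\{W^2,|W|\}$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Energy estimate}\label{s53}

\begin{prop}\label{energy}
We have $\Av\EE\big[(\bar g_t(x)-\varphi_t(x))^2\big]\le CN^{-\kappa}$.
\end{prop}

\begin{proof}
Inner products and norms refer to the counting measure on $\TT_N$. Let
\[
\Delta^*f(x)=\sum_zp(z)[f(x-z)-f(x)],
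\]
and let $\Delta_s$ and $\Delta_a$ be the symmetric and antisymmetric parts of this operator. For frequencies $\vartheta\in[-\pi,\pi]^d$, the symbol of $-\Delta_s$ is at least $c|\vartheta|^2$. The symbol of $\Delta_a$ is $O(|\vartheta|^3)$, because $p$ has mean zero. Put
\[
B=(N^{-2}-\Delta_s)^{-1},\qquad \xi=\bar\eta-\varrho_t,\qquad w=\bar g-\varphi_t,\qquad U=\<\xi,B\xi\>.
\]
Then $\|B\xi\|\le N\sqrt U$ and $\|\Delta_aB\xi\|\le C\|\nabla\xi\|$, where $\nabla$ is the nearest-neighbour discrete gradient.

We have $L\bar\eta=\Delta^*\bar g$ and, by Taylor's formula, $\partial_t\varrho_t=\Delta^*\varphi_t+O(N^{-3})$. A jump changes $\bar\eta$ by the difference $j$ of two translates of $J$ at bounded distance. For such a function, $\<j,Bj\>\le C\|J\|^2\le Cr^{-d}$. Using $\Delta_sB=N^{-2}B-I$, we obtain
\begin{equation}\label{dU}
(\partial_t+L)U\le-2\<\xi,w\>+\frac2N\sqrt U\,\|w\|+C\|\nabla\xi\|\,\|w\|+CN^{d/2-2}\sqrt U+Cr^{-d}|\eta|.
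\end{equation}
The form of $J$ gives $|\nabla\bar\eta|\le C\bar\eta/r\le C\bar g/r$ at each site. Therefore $\|\nabla\xi\|\le Cr^{-1}(\|w\|+N^{d/2})$.

It remains to bound $\xi w$ from below. Fix $K\ge\max\{\Phi(\max\gamma)+1,\,2a_1\max\gamma\}$. At a site where $\bar g>K$, we have $w>0$ and, since $\bar\eta\ge\bar g/a_1$, also $\xi\ge w/(2a_1)$. At a site where $\bar g\le K$, we write $\xi=[R(\bar g)-R(\varphi_t)]+[\bar\eta-R(\bar g)]$ and use that $R'\ge c$ on $[0,K]$. In both cases,
\[
\xi w\ge cw^2-C\mathcal E,\qquad\text{where }\mathcal E=|\bar\eta-R(\bar g)|\,\Ind{\bar g\le K}.
\]
Insert these bounds in \eqref{dU} and apply Young's inequality. For $N$ large,
\[
\frac d{dt}\EE U+c\,\EE\|w\|^2\le\frac C{N^2}\,\EE U+\frac{CN^d}r+C\sum_x\EE\,\mathcal E(x).
\]
By \eqref{init}, the initial value of $\EE U$ is at most $C_0N^{d+2-\kappa}$. Lemma \ref{bulk}, with $u(k)=k$ and $J'=J$, gives $\Av\EE\,\mathcal E\le CN^{-1/4}$. Gronwall's inequality on $[0,TN^2]$ then yields $\Av\EE w^2\le C(N^{-\kappa}+r^{-1}+N^{-1/4})$.
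\end{proof}

\begin{proof}[Proof of Lemma \ref{sparse}]
Take $u(k)=\Ind{k\ge1}$, and choose $c_0>0$ such that $\tilde u(\varphi_t(x))\ge2c_0$ for all $t$ and $x$. Let $K$ be as in the previous proof, so that $|\bar g-\varphi_t|\ge1$ whenever $\bar g>K$. Lemma \ref{bulk} and Proposition \ref{energy} give, for $\ell'\le r$,
\[
\Av\EE\,\big|o_t^{\ell'}(x)-\tilde u(\varphi_t(x))\big|\le C\big((\ell')^{-d/2}+N^{-\kappa/2}\big).
\]
Given $\ell\le N$, take $\ell'=\lfloor\sqrt\ell\rfloor\le r$. The quantity $o^\ell(x)$ differs by at most $C\ell^{-1/2}$ from the average of $o^{\ell'}(x+z)$ over $z\in\Lambda_\ell$. By convexity,
\[
\Av\EE\big(2c_0-o^\ell_t(x)\big)_+\le C\big(\ell^{-1/2}+N^{-\kappa/2}\big)\le C\ell^{-\kappa/2}.
\]
Markov's inequality finishes the proof.
\end{proof}

\subsection{Replacement Lemma at the tagged particle}
For a bounded function $v$ on $\{1,2,\dots\}$ and $\varphi>0$, let $\hat v(\varphi)$ be the mean of $k\mapsto kv(k)$ at parameter $\varphi$, divided by $R(\varphi)$. In particular, $\hat\sigma(\Phi(\rho))=\Phi(\rho)/\rho$. Define
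\[
V_t(\eta,x)=v(\eta(x))-\hat v(\varphi_t(x)),\qquad I_s=\frac1{N^2}\int_0^{sN^2}V_t(\eta_t,X_t)\,dt .
\]

\begin{lema}[Replacement Lemma]\label{tagged}
For every bounded $v$, we have $\lim_{N\to\infty}\EE\big[\sup_{s\le T}I_s^2\big]=0$.
\end{lema}

We deduce it from the next statement.

\begin{lema}\label{weak}
Let $0<s<s'\le T$, and let $G_N$ be $\mathcal F_{sN^2}$-measurable with values in $[0,1]$. Then $\EE[G_N(I_{s'}-I_s)]\to0$.
\end{lema}

\begin{proof}[Proof of Lemma \ref{tagged}]
The process $I$ is adapted, bounded and Lipschitz, uniformly in $N$. Divide $[0,s]$ into $n$ equal parts with endpoints $s_j$. Since $I_0=0$,
\[
I_s^2\le2\sum_{j=1}^{n-1}I_{s_j}(I_{s_{j+1}}-I_{s_j})+\frac Cn.
\]
Apply Lemma \ref{weak} to multiples of the positive and negative parts of $I_{s_j}$. This gives $\limsup_N\EE I_s^2\le C/n$ for every $n$. The Lipschitz bound then allows us to take the supremum over $s$.
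\end{proof}

\begin{proof}[Proof of Lemma \ref{weak}]
The measure $\EE[G_N\Ind{\eta_{sN^2}=\eta,\,X_{sN^2}=x}]$ is bounded by $m_{sN^2}$. Replace it by its minimum with $MN^{-d}\mu^*_{sN^2}$. This removes a mass at most $D_{sN^2}(M)$. Let the remaining measure evolve by the forward equation. At a later time $t$ it has the form $N^{-d}Q_t\mu_t^*$ with $0\le Q_t\le M$, where we set $Q_t=0$ on the zero set of $\mu_t^*$. Write $\Av'$ for $\Av$ with the time integral restricted to $[sN^2,s'N^2]$. By Theorem \ref{t1} and the Markov property, it suffices to prove that, for fixed $M$,
\begin{equation}\label{goal}
\Av'\,\EE\big[Q_t(\eta_t,x)\,\eta_t(x)\,V_t(\eta_t,x)\big]\longrightarrow0 .
\end{equation}

Let $\mathsf r(a,b)$ be the transition rates of $(\eta,X)$. Since $\mu_t^*$ and $Q_t\mu_t^*$ both solve the forward equation,
\[
\frac d{dt}\sum_a\mu_t^*(a)Q_t(a)^2=-\sum_{a,b}\mu_t^*(a)\,\mathsf r(a,b)\,\big(Q_t(b)-Q_t(a)\big)^2 .
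\]
Consider the transition in which the tag stays at $x$ and another particle jumps from $y$ to $y+e$, starting from the configuration $\zeta+\delta_y$. Its weight $\mu_t^*(a)\mathsf r(a,b)$ is $p(e)\psi_t(\zeta,y)\zeta(x)$, both for $y\ne x$ and for $y=x$. Also, $\sum_a\mu^*_t(a)Q_t(a)^2\le CM^2N^d$. Thus, for every $w\in\TT_N$ and every $e$ in the support of $p$,
\begin{equation}\label{diss}
\Av'\sum_\zeta\psi_t(\zeta,x+w)\,\zeta(x)\,\big[Q_t(\zeta+\delta_{x+w},x)-Q_t(\zeta+\delta_{x+w+e},x)\big]^2\le\frac{CM^2}{N^2}.
\end{equation}
Define
\[
\Psi_t(\zeta,x,y)=\psi_t(\zeta,y)\,Q_t(\zeta+\delta_y,x)\,\Ind{\zeta(x)\ge1}.
\]
By \eqref{diss}, the Cauchy--Schwarz inequality and Lemma \ref{db},
\[
\Av'\sum_\zeta\big|\Psi_t(\zeta,x,x+w)-\Psi_t(\zeta,x,x+w+e)\big|\le CM/N.
\]
Summing along a path from $0$ to $z$, we get
\begin{equation}\label{move}
\Av'\sum_\zeta\big|\Psi_t(\zeta,x,x)-\Psi_t(\zeta,x,x+z)\big|\le CM|z|/N .
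\end{equation}

For given $(t,x)$, apply Lemma \ref{stein} with $\varphi=\varphi_t(x)$ to the function $u(k)=k[v(k)-\hat v(\varphi)]$, with $u(0)=0$. As $\tilde u(\varphi)=0$, we obtain a function $h=h_{t,x}$, bounded uniformly in $(t,x)$, such that $h(0)=0$ and
\begin{equation}\label{hV}
\eta(x)V_t(\eta,x)=g(\eta(x))\,h(\eta(x)-1)-\varphi_t(x)\,h(\eta(x)).
\end{equation}
Because $h(0)=0$, the indicator in $\Psi_t$ disappears after multiplication by $h(\zeta(x))$. So \eqref{mecke} gives, for $z\neq0$,
\begin{align*}
\sum_\zeta h(\zeta(x))\Psi_t(\zeta,x,x)&=\EE\big[g(\eta_t(x))\,h(\eta_t(x)-1)\,Q_t(\eta_t,x)\big],\\
\sum_\zeta h(\zeta(x))\Psi_t(\zeta,x,x+z)&=\EE\big[g(\eta_t(x+z))\,h(\eta_t(x))\,Q_t(\eta_t,x)\big].
\end{align*}
Average over $z$ with the weights $J(z)$, recalling that $J(0)\le Cr^{-d}$. By \eqref{move} and \eqref{hV}, the expression in \eqref{goal} equals
\[
\Av'\,\EE\big[(\bar g_t(x)-\varphi_t(x))\,h(\eta_t(x))\,Q_t(\eta_t,x)\big]+O\big(M(r/N+r^{-d})\big).
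\]
Proposition \ref{energy} shows that it tends to zero.
\end{proof}

\section{Characterization of the Limit Points}\label{s6}

Write $\mathsf a(s,u)=\Phi(\rho(s,u))/\rho(s,u)$.

\begin{prop}\label{limit}
Let $(x^1,\dots,x^{n_0})$ be a limit point of $(x^{N,1},\dots,x^{N,n_0})$. Then it is a continuous martingale started from $(u_1,\dots,u_{n_0})$, and
\[
\<x^i,x^j\>_s=\Ind{i=j}\,\Gamma\int_0^s\mathsf a(s',x^i_{s'})\,ds' .
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{tagged} with $v=\sigma$ to each of the tagged particles. By \eqref{qv}, the process
\[
y_s^{N,i}\otimes y_s^{N,j}-\Ind{i=j}\,\Gamma\int_0^s\mathsf a(s',x^{N,i}_{s'})\,ds'
\]
differs from a martingale by a term that tends to zero in $L^2$, uniformly in $s\le T$. This process and $y^{N,i}$ are functionals of the trajectories that are continuous at continuous paths. They are uniformly integrable by Proposition \ref{tight}. Hence their limits are martingales in the filtration of the limit process.
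\end{proof}

\section{Uniqueness}\label{s7}

\begin{proof}[Proof of Theorem \ref{t2}]
The function $\mathsf a$ is smooth, periodic in space, and takes values in $[a_0,a_1]$. Consider a limit point, and set
\[
B^i_s=\int_0^s\mathsf a(s',x^i_{s'})^{-1/2}\,\Gamma^{-1/2}\,dx^i_{s'} .
\]
By Proposition \ref{limit} and L\'evy's characterization, the $B^i$ are independent standard Brownian motions. Each $x^i$ solves \eqref{sde} driven by $B^i$. The coefficient of that equation is Lipschitz, so it has a unique strong solution. The limit point is therefore the law described in the statement, and Proposition \ref{tight} gives the convergence of the whole sequence.
\end{proof}

\appendix

\section{Stein's equation at one site}

\begin{lema}\label{stein}
Let $K>0$, and let $u$ satisfy $|u(k)|\le b(1+k)$. For $\varphi\in[0,K]$ and $k\ge0$, set
\[
h_\varphi(k)=\sum_{j>k}\big(u(j)-\tilde u(\varphi)\big)\,\frac{\varphi^{j-k-1}}{g(k+1)\cdots g(j)} .
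\]
Then $|h_\varphi(k)|+|\partial_\varphi h_\varphi(k)|\le C_Kb$, and
\begin{equation}\label{poisson}
u(k)-\tilde u(\varphi)=g(k)\,h_\varphi(k-1)-\varphi\,h_\varphi(k),
\end{equation}
where the first term on the right is zero for $k=0$. In particular, $h_\varphi(0)=0$ if $\varphi>0$ and $u(0)=\tilde u(\varphi)$.
\end{lema}

\begin{proof}
For $k\ge1$, the two series in \eqref{poisson} cancel except for the term $j=k$. For $k=0$, the identity says that $u-\tilde u(\varphi)$ has mean zero. Next, $|\tilde u|+|\tilde u'|\le C_Kb$ on $[0,K]$, and so $|u(j)-\tilde u(\varphi)|\le C_Kb\,g(j)$ for $j\ge1$. By \eqref{g}, the term $j=k+1+i$ of the series is at most $C_Kb\,(K/a_0)^i/i!$. The derivative is estimated term by term in the same way.
\end{proof}

\section{A local bound for martingales with fixed covariance}

The proof below follows Lindeberg's replacement method.

\begin{lema}\label{local}
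Let $(S_j)$ be an adapted process in $\ZZ^d$ with deterministic initial value. Assume that its steps are bounded by a constant $R_0$ and have conditional mean zero and conditional covariance $\Gamma$. For every $B>0$ there is $C=C(B,R_0,\Gamma)$ such that
\[
\PP(S_j\equiv z\ \mathrm{mod}\ N)\le Cj^{-d/2},\qquad 1\le j\le BN^2,\quad z\in\ZZ^d .
\]
\end{lema}

\begin{proof}
Let $G_t$ be the centred Gaussian density of covariance $t\Gamma$, periodized over $N\ZZ^d$. Then $\sup G_t\le Ct^{-d/2}$ for $t\le BN^2$. By the semigroup property, both $\sup G_t$ and $\sup_{y\in\RR^d}\EE G_t(S_i-y)$ are non-increasing in $t$.

Let $\xi$ be bounded by $R_0$, with mean zero and covariance $\Gamma$. Expand to third order in space and to second order in time, and use the heat equation. For $t\ge1$ we get
\[
\big|\EE G_t(x+\xi)-G_{t+1}(x)\big|\le Ct^{-3/2}G_{3t}(x).
\]
Fix $b\ge1$ and put $v_j=\sup_y\EE G_b(S_j-y)$. A telescopic sum gives, with $t_i=b+j-i-1$,
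\[
\EE G_b(S_j-y)\le G_{b+j}(S_0-y)+C\sum_{i=0}^{j-1}t_i^{-3/2}\,\EE G_{3t_i}(S_i-y).
\]
If $i<j/2$, then $t_i\ge j/2$ and the expectation on the right is at most $Cj^{-d/2}$. For the other indices it is at most $v_i$. Since $\sum_it_i^{-3/2}\le Cb^{-1/2}$,
\[
v_j\le Cj^{-d/2}+Cb^{-1/2}\max_{j/2\le i<j}v_i ,
\]
with $C$ independent of $b$. Choose $b$ such that $2^{d/2}Cb^{-1/2}\le1/2$. By induction, $v_j\le2Cj^{-d/2}$. Finally, $G_b(S_j-z)\ge cb^{-d/2}$ when $S_j\equiv z$ modulo $N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bmns} R. Baldasso, O. Menezes, A. Neumann and R. R. Souza, \emph{Exclusion process with slow boundary}, J. Stat. Phys. 167 (2017), 1112--1142; arXiv:1407.7918.

\bibitem{bs} E. Bolthausen and A.-S. Sznitman, \emph{On the static and dynamic points of view for certain random walks in random environment}, Methods Appl. Anal. 9 (2002), 345--375.

\bibitem{bx} T. C. Brown and A. Xia, \emph{Stein's method and birth-death processes}, Ann. Probab. 29 (2001), 1373--1403.

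\bibitem{cy} C.-C. Chang and H.-T. Yau, \emph{Fluctuations of one-dimensional Ginzburg--Landau models in nonequilibrium}, Comm. Math. Phys. 145 (1992), 209--234.

\bibitem{govw} N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg, \emph{A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit}, Ann. Inst. Henri Poincar\'e Probab. Stat. 45 (2009), 302--351.

\bibitem{gpv} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. 118 (1988), 31--59.

\bibitem{hls} M. Hudiani, C. Landim and S. Sethuraman, \emph{Singular diffusion limit of a tagged particle in zero range processes with Sinai-type random environment}, arXiv:2502.17365.

\bibitem{js} J. Jacod and A. N. Shiryaev, \emph{Limit Theorems for Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem{jank} H. Jankowski, \emph{Nonequilibrium density fluctuations for the zero range process with colour}, arXiv:math/0607505.

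\bibitem{jls} M. Jara, C. Landim and S. Sethuraman, \emph{Nonequilibrium fluctuations for a tagged particle in mean-zero one-dimensional zero-range processes}, Probab. Theory Related Fields 145 (2009), 565--590.

\bibitem{jls2} M. Jara, C. Landim and S. Sethuraman, \emph{Nonequilibrium fluctuations for a tagged particle in one-dimensional sublinear zero-range processes}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 611--637.

\bibitem{kl} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{kv} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986), 1--19.

\bibitem{lsu} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

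\bibitem{ll} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{mmm} D. Marahrens, A. Menegaki and C. Mouhot, \emph{A consistency-stability approach to scaling limits of zero-range processes}, arXiv:2412.16714.

\bibitem{quastel} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. 45 (1992), 623--679.

\bibitem{rs} F. Rassoul-Agha and T. Sepp\"al\"ainen, \emph{An almost sure invariance principle for random walks in a space-time random environment}, Probab. Theory Related Fields 133 (2005), 299--314.

\bibitem{rez} F. Rezakhanlou, \emph{Propagation of chaos for symmetric simple exclusions}, Comm. Pure Appl. Math. 47 (1994), 943--957.

\bibitem{saada} E. Saada, \emph{Processus de z\'ero-range avec particule marqu\'ee}, Ann. Inst. H. Poincar\'e Probab. Statist. 26 (1990), 5--17.

\end{thebibliography}

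\end{document}
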